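# Classification of amenable group actions on nuclear $\mathcal O_\infty$-stable C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify amenable, isometrically shift-absorbing actions of second countable locally compact groups on separable nuclear C\*-algebras with arbitrary primitive ideal space. The invariant is ideal-related equivariant $KK$-theory. For discrete groups we show that shift-absorption amounts to $\mathcal O_\infty$-stability and an outerness condition. For Haagerup groups without compact subgroups, we deduce that such actions on bundles of stable Kirchberg algebras correspond exactly to bundles over the Borel construction.

## 1. Introduction

Let a locally compact group $G$ act on a space $X$. Which C\*-algebras with primitive ideal space $X$ carry an action covering the given one, and how are these actions classified? Crocker, Kumjian, Raeburn and Williams [CKRW] treated both questions for continuous-trace algebras. Their tool was the equivariant Brauer group, which Tu [Tu] later identified with a groupoid cohomology group.

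We consider these questions for separable nuclear $\mathcal O_\infty$-stable algebras. The best previous results are as follows.

* For **trivial $G$**, Kirchberg [Ki] and Gabe [G3] classified the stable algebras by ideal-related $KK$-theory.
* For **$X$ a point**, Gabe and Szabó [GS] classified amenable, isometrically shift-absorbing actions by $KK^G$. Gardella [Ga] recently proved a counterpart for simple stably finite algebras.
* For **equivariantly $\mathcal O_2$-stable** actions of this kind, whose $KK$-theory vanishes, Pagliero and Szabó [PS] showed that the action on $X$ is a complete invariant. Pagliero [Pa] solved the corresponding lifting problem.
* For **$G=\mathbb R$**, Szabó [S1] classified Rokhlin flows.
* Dadarlat and Pennig [DP] classified **bundles** with stabilized strongly self-absorbing fibre; see [EP, Km] for versions with compact groups. Meyer [Me] and Gabe–Szabó proved Izumi's conjecture, which matches outer actions of torsion-free amenable groups on a stable Kirchberg algebra with bundles over $BG$.

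Szabó [S3] has also proved a uniqueness theorem for absorbing representations in ideal-related equivariant $KK$-theory. To my knowledge, classification for general $G$ and $X$ has remained open. It is our main result.

Throughout, $G$ is second countable and locally compact, and $G$-algebras are separable. Definitions are recalled in Section 2.

**Theorem A.** *Let $(A,\alpha)$ and $(B,\beta)$ be nuclear $G$-algebras whose primitive ideal spaces are equivariantly identified with a $G$-space $X$. Suppose that $\alpha$ and $\beta$ are amenable and isometrically shift-absorbing. Then every invertible $\kappa\in KK^G(X;A,B)$ is the class of an equivariant Morita equivalence over $X$.*

*If $A$ and $B$ are stable, or if they are unital and $\kappa_*[1_A]=[1_B]$ in $K_0(B)$, then $\kappa$ is the class of a cocycle conjugacy over $X$.*

Conversely, a cocycle conjugacy over $X$ gives an invertible class. Nothing is assumed about $X$ or the action on it, and no UCT is needed.

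For discrete groups, shift-absorption has an elementary description. Call $\alpha$ *residually outer* if no $g\ne1$ fixes pointwise a nonempty locally closed subset of the spectrum $\hat A$. This holds if $G$ acts freely on $\operatorname{Prim}A$. If $\operatorname{Prim}A$ is Hausdorff, it says, by Kishimoto's theorem [Ks], that each stabilizer acts outerly on its simple fibre.

**Theorem B.** *An action of a countable discrete group on a separable nuclear C\*-algebra $A$ is isometrically shift-absorbing if and only if it is residually outer and $A\cong A\otimes\mathcal O_\infty$.*

For simple $A$ this is [GS, Theorem 3.15]. Together, Theorems A and B classify all residually outer actions of countable amenable groups on separable, stable, nuclear, $\mathcal O_\infty$-stable algebras.

Now let $X$ be a second countable locally compact Hausdorff $G$-space, as in [CKRW], and let $D$ be a stable Kirchberg algebra. A *$D$-system* is the section algebra of a locally trivial $D$-bundle $\mathbb A\to X$, together with an amenable, isometrically shift-absorbing action covering the action on $X$. Put $X_G=(EG\times X)/G$.

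**Theorem C.** *Suppose that $G$ has the Haagerup property and no nontrivial compact subgroup. Then $\mathbb A\mapsto(EG\times\mathbb A)/G$ induces a bijection*
$$\{D\text{-systems}\}\big/\text{cocycle conjugacy over }X\ \longrightarrow\ [X_G,B\operatorname{Aut}(D)].$$
*In particular, a $D$-bundle over $X$ admits an action covering the given one if and only if it extends to $X_G$.*

For $X$ a point, this contains Izumi's conjecture. There are two further special cases.

* If $G$ is contractible, then $X\to X_G$ is a homotopy equivalence. So every $D$-bundle underlies exactly one $D$-system up to cocycle conjugacy over $X$. This is the analogue of the lifting theorem for flows in [CKRW].
* If $D=\mathcal D\otimes\mathcal K$ with $\mathcal D$ strongly self-absorbing, the right side is the Dadarlat–Pennig group $E^1_{\mathcal D}(X_G)$. The Borel construction respects tensor products, so this group is the equivariant Brauer group with fibre $D$.

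**Method.** We embed $KK$-theory in the $K$-theory of a category of asymptotic intertwiners. A uniform domination estimate produces a scaling element there, and hence a full properly infinite projection. Existence and uniqueness of morphisms then reduce to Cuntz's description of $K_0$. Neither a stable uniqueness theorem nor an equivariant embedding theorem is used.

The category is modelled on localization algebras [DWW] and on Gabe's asymptotic Murray–von Neumann equivalence [G2]. We also use ideas of Blackadar–Cuntz on scaling elements [BC], of Kirchberg and Phillips on reparametrization [Ph], of Szabó on cocycle morphisms [S2], and of Gabe–Szabó on averaging [GS]. Section 8 adapts ideas of Kumjian [Ku] and Meyer [Me].

## 2. Preliminaries

### Correspondences

A *correspondence* from $A$ to $B$ is a countably generated $G$-equivariant Hilbert $B$-module $F$ with a nondegenerate equivariant left action of $A$. It is *proper* if $A$ acts by compact operators. We write $\theta_{\xi,\eta}=\xi\langle\eta,\cdot\rangle$ and $g(T)=gTg^{-1}$. Operators on $F$ also act on $H\otimes F$ for any Hilbert space $H$.

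We write elements of $A\times G$ as $z=ag$, with
$$(ag)(a'h)=a\alpha_g(a')\,gh,\qquad (ag)^*=\alpha_g^{-1}(a^*)\,g^{-1}.$$
They act on $F$ by $\xi\mapsto a(g\xi)$. For $T\in\mathcal L(F,F')$ we have $[T,ag]=(Ta-a\,g(T))g$ and $\|[T^*,z^*]\|=\|[T,z]\|$.

*All limits involving a variable $z\in A\times G$ are in norm and uniform on compact sets.*

Fix an equivariant map $\Lambda$ from the closed ideals of $A$ to those of $B$ that preserves suprema and compact containment. Here $I$ is compactly contained in $J$ if every family of ideals whose closed sum contains $J$ has a finite subfamily whose sum contains $I$. For example, the ideal generated by $(a-\delta)_+$ is compactly contained in the ideal generated by $a\ge0$.

Call $F$ *admissible* if $\overline{\operatorname{span}}\langle F,IF\rangle\subseteq\Lambda(I)$ for every ideal $I$, invariant or not. Call it *full* if equality always holds.

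If $F_0$ is a correspondence without a $G$-action, let $\operatorname{Ind}F_0$ be the completion of $C_c(G,F_0)$ with
$$(a\xi b)(h)=\alpha_h^{-1}(a)\xi(h)\beta_h^{-1}(b),\quad (g\xi)(h)=\xi(g^{-1}h),\quad\langle\xi,\eta\rangle=\int\beta_h\langle\xi(h),\eta(h)\rangle\,dh.$$
Taking functions concentrated near $1\in G$ shows that every coefficient $\langle\xi,a\xi\rangle$ of $F_0$ is a limit of such coefficients of $\operatorname{Ind}F_0$. Since $\Lambda$ is equivariant, $\operatorname{Ind}F_0$ is full whenever $F_0$ is.

### KK-theory

A *cycle* is an operator $T\in\mathcal L(F_+,F_-)$ between admissible correspondences such that:

* $(T^*T-1)a$ and $(TT^*-1)a$ are compact for $a\in A$;
* $Ta-a\,g(T)$ is compact and norm-continuous in $(a,g)$.

Averaging against a probability density in $C_c(G)$ makes $T$ itself $G$-continuous, as in [K2]. Homotopies are cycles over $C([0,1],B)$ with admissible fibres. The homotopy classes form a group $KK^G_\Lambda(A,B)$. A proper admissible $E$ defines a class $[E]$, with $F_+=E$ and $F_-=0$.

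Admissibility concerns only the modules, and is compatible with countable direct sums and interior tensor products. Kasparov's construction [K2] therefore gives an associative product $KK^G_\Lambda\times KK^G_{\Lambda'}\to KK^G_{\Lambda'\Lambda}$.

If $\Lambda$ comes from identifications $\operatorname{Prim}A=X=\operatorname{Prim}B$, we write $KK^G(X;A,B)$. When $X$ is Hausdorff, $C_0(X)$-linear cycles are admissible. So an equivalence in Kasparov's $\mathcal RKK^G(X;A,B)$ gives one in $KK^G(X;A,B)$.

### The hypotheses

We use the following form of amenability [OS]. The action $\alpha$ is *amenable* if there is a net $\zeta\in C_c(G,A)$ in the unit ball of $L^2(G)\otimes A$ such that
$$\langle\zeta,\zeta\rangle\to1\text{ strictly},\qquad a\zeta-\zeta a\to0,\qquad(g\zeta-\zeta)a\to0$$
for all $a\in A$, uniformly for $g$ in compact sets. Every action of an amenable group is amenable.

Let $\mathcal H=L^2(G)\otimes\ell^2$, with the regular representation on the first factor. The action $\beta$ is *isometrically shift-absorbing* if for each $v\in\mathcal H$ there is a bounded $G$-equicontinuous sequence $s_n(v)\in B$ such that, for all $b,v,w,g$,
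$$[s_n(v),b]\to0,\quad s_n(v)^*s_n(w)b\to\langle v,w\rangle b,\quad\big(\beta_g(s_n(v))-s_n(gv)\big)b\to0.$$
For $G\neq1$ this is the notion of [GS, Definition 3.7 and Proposition 3.8]. It gives a unital copy of $\mathcal O_\infty$ in the central sequence algebra, so it implies $B\cong B\otimes\mathcal O_\infty$. For $G=1$ it is equivalent to this.

Both properties pass to the tensor product with any $G$-algebra.

A *cocycle conjugacy* is an isomorphism $\varphi:A\to B$ with a strictly continuous $\beta$-cocycle $u:G\to UM(B)$ such that $\varphi\alpha_g=\operatorname{Ad}(u_g)\beta_g\varphi$. It is *over $X$* if it induces the identity on $X$.

### Quoted results

**(Q1)** ([KR, 4.2]; [G1, Theorem 2.5].) Let $A$ be nuclear and let $C$ be any C\*-algebra. Let $\mathscr P$ be a convex cone of completely positive maps $A\to C$ that is *operator convex*, meaning closed under
$$\rho\mapsto\sum_{i,j}c_i^*\rho(a_i^*\,\cdot\,a_j)c_j\qquad(a_i\in A,\ c_i\in C).$$
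Suppose $\psi$ is completely positive and, for each $a\ge0$, $\psi(a)$ lies in the closed ideal generated by $\{\rho(a):\rho\in\mathscr P\}$. Then $\psi$ lies in the point-norm closure of $\mathscr P$.

**(Q2)** ([G2, Theorem 6.1].) If $A$ and $B$ are separable and nuclear and $B$ is $\mathcal O_\infty$-stable, there is a homomorphism $\varphi:A\to B$, not necessarily equivariant, such that $\varphi(I)$ generates $\Lambda(I)$ for every $I$. Thus $\operatorname{Ind}\overline{\varphi(A)B}$ is a full correspondence.

**(Q3)** ([GS, Proposition 3.9].) An amenable, isometrically shift-absorbing action $\beta$ is cocycle conjugate to $\beta\otimes\mathrm{id}_{\mathcal O_\infty}$.

**(Q4)** ([Cu, Theorem 1.4].) If a C\*-algebra contains a full properly infinite projection, then every element of its $K_0$-group is the class of such a projection. Two such projections with the same class are Murray–von Neumann equivalent.

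*In Sections 3–6, $A$ and $B$ are nuclear, both actions are amenable, and $\beta$ is isometrically shift-absorbing.* Stabilization changes neither these hypotheses nor the theory of correspondences, so we assume there that $A$ and $B$ are stable.

## 3. The asymptotic index

An *asymptotic intertwiner* between admissible correspondences is a bounded norm-continuous path $(T_t)_{t\ge0}$ in $\mathcal L(F,F')$ with $[T_t,z]\to0$. Let $\mathcal A(F,F')$ be the space of these paths, modulo those with $T_ta\to0$ for all $a\in A$. Let $\mathcal C(F,F')$ consist of the classes of paths of compact operators. Then $\mathcal A$ is a unital C\*-category and $\mathcal C$ is a closed ideal. Write $\mathcal C(F)=\mathcal C(F,F)$, and likewise for $\mathcal A$.

Fix a continuous approximate unit $(c_t)$ of $A$. It represents $1_F$ for every $F$. Hence $T\in\mathcal A$ lies in $\mathcal C$ whenever every $T_ta$ is compact. In particular, $1_E\in\mathcal C(E)$ when $E$ is proper.

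A *localizer* on $F$ is an asymptotic intertwiner $e$ made of compact positive contractions converging strictly to $1$. Localizers exist by [K2, Lemma 1.4] and linear interpolation.

Let $K_0(\mathcal C)$ be the direct limit of the groups $K_0(\mathcal C(F))$ under the corner inclusions $\mathcal C(F)\subseteq\mathcal C(F\oplus F')$.

Given a cycle $T:F_+\to F_-$ and a localizer $e$ on $F_+$, the path $T(1-e_t)$ is an asymptotic intertwiner. It is unitary modulo $\mathcal C$, and its class modulo $\mathcal C$ does not depend on $e$. Let $L(T)\in K_0(\mathcal C)$ be its index.

**Proposition 3.1.** *$L$ defines an injective homomorphism $KK^G_\Lambda(A,B)\to K_0(\mathcal C)$, and $L[E]=[1_E]$ for proper admissible $E$.*

*Proof.* The formula for $L[E]$ is immediate. The index is additive and invariant under unitary equivalence and operator homotopy. It vanishes on a degenerate cycle, since the constant path $T$ is then a unitary lift to $\mathcal A$.

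For general homotopies we use Kasparov's argument. Take a homotopy with underlying graded module $\mathbf F$. For an even Fredholm module $m$ over $C[0,1]$ on a Hilbert space $H$, form a Kasparov product of the homotopy with $B\otimes m$. This is a cycle on the admissible module $\mathbf F\otimes_{C[0,1]}H$.

By the standard properties of products, this cycle is unique up to operator homotopy and additive in $m$. It changes by an operator homotopy when $m$ does, and can be chosen degenerate when $m$ is degenerate ([K2, §2], [Bl, 18.4]). The evaluations at $0$ and $1$ become operator homotopic after adding degenerate modules ([K1, §6], [Bl, 18.5]). So $L$ agrees on the two ends of the homotopy.

Now suppose $L(\kappa)=0$. After adding degenerate cycles, we may represent $\kappa$ by $T:F\to F$ with vanishing index in $K_0(\mathcal C(F))$. By exactness of $K$-theory, after adding an identity operator, $T(1-e)$ lifts modulo $\mathcal C$ to a unitary in $\mathcal A(F)$. So there is an asymptotic intertwiner $U$ with
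$$U_t-T\ \text{compact},\qquad(U_t^*U_t-1)a\to0,\qquad(U_tU_t^*-1)a\to0.$$
Choose $t_n\to\infty$ so slowly that $\|U_{t_{n+1}}-U_{t_n}\|\to0$. Then $\bigoplus_{n\ge0}U_{t_n}$ and $\bigoplus_{n\ge0}U_{t_{n+1}}$ are cycles on $\ell^2\otimes F$ that differ by a compact operator. The first is also isomorphic to the direct sum of the second and $U_{t_0}$. Hence $\kappa=[U_{t_0}]=0$. ∎

## 4. Uniform domination

We shall twice use the identity, valid for $c=c^*\in A$,
$$[cV,a]^*[cV,a]=a^*(V^*c^2V)a-a^*(V^*cacV)-(V^*ca^*cV)a+V^*ca^*acV.\tag{1}$$
It shows that $\|[cV,a]\|$ depends continuously on finitely many values of the map $V^*(\cdot)V$.

Call a bounded sequence of operators $Z_n:F'\to H\otimes F$ *tight* if for every $\varepsilon>0$ some $k\in\mathcal K(F)$ satisfies $\sup_n\|(1-k)Z_n\|<\varepsilon$. Equivalently, $e_tZ_n\to Z_n$ uniformly in $n$ for any localizer $e$ on $F$. Tightness is preserved by finite sums, left multiplication by $A$, and right multiplication by bounded sequences.

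**Lemma 4.1.** *Let $F$ be full and $F'$ admissible. Let $S\subseteq A$ and $K\subseteq G$ be compact, and let $\varepsilon>0$. There is a tight sequence of contractions $Z_n\in\mathcal K(F',\mathcal H\otimes F)$ such that, for every $y\in\mathcal K(F')$,*
$$\limsup_n\sup_{z\in S\times K}\|[Z_n,z]\|\le\varepsilon,\qquad\limsup_n\sup_{a\in S}\|(1-Z_n^*Z_n)ay\|\le\varepsilon\|y\|.$$

*Proof. Step 1.* We first treat $K=\{1\}$, with $\ell^2$ in place of $\mathcal H$. We may assume that $S$ is finite.

Let $(y_n)$ be an approximate unit of $\mathcal K(F')$ that is quasicentral for $A$. The maps $a\mapsto(V_n^*aV_n)_n$, with $(V_n)$ a tight sequence in $\mathcal K(F',\ell^2\otimes F)$, form an operator convex cone of maps $A\to\ell^\infty(\mathcal K(F'))$. We claim that its closure contains $a\mapsto(y_nay_n)_n$.

Fix $a\ge0$ and $\delta>0$. By fullness, the elements $\langle\xi,a\xi\rangle$ with $\xi\in F$ generate $\Lambda(\overline{AaA})$. Since $\Lambda$ preserves compact containment, there are $\xi_1,\dots,\xi_m\in F$ and $\eta>0$ such that, with $b=\sum_i\langle\xi_i,a\xi_i\rangle$,
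$$\Lambda\big(\overline{A(a-\delta)_+A}\big)\subseteq J:=\overline{B(b-\eta)_+B}.$$
By admissibility, the positive operator $y_n(a-\delta)_+y_n$ lies in $\mathcal K(F'J)$. It is therefore within $\delta$ of a finite sum $\sum_j\theta_{\mu_j(b-\eta)_+,\mu_j}$, where the $\mu_j\in F'$ depend on $n$.

Put $f(t)=((t-\eta)_+/t)^{1/2}$, and let $V_n$ be the column $(\theta_{\xi_i,\mu_jf(b)})_{i,j}$. Then $V_n^*aV_n$ equals that finite sum. Since $f(t)^2\le(t-\eta)_+/\eta$,
$$\|TV_n\|^2\le\eta^{-1}(\|a\|+\delta)\sum_i\|T\xi_i\|^2\qquad(T\in\mathcal L(F)).$$
So $(V_n)$ is bounded and tight, and $\sup_n\|V_n^*aV_n-y_nay_n\|\le2\delta$. The claim follows from (Q1).

Choose a positive contraction $c\in A$ that is almost a unit for $S$. Choose a tight $(V_n)$ such that $V_n^*(\cdot)V_n$ is close to $y_n(\cdot)y_n$, uniformly in $n$, on the elements occurring in (1) for $a\in S$. Put $R_n=cV_n$. Then $R_n^*R_n$ is uniformly close to $y_nc^2y_n$, and $\|[R_n,a]\|$ is uniformly close to
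$$\|[cy_n,a]\|\le\|[c,a]\|+\|[y_n,a]\|.$$
After a slight rescaling, $(R_n)$ is the required sequence.

*Step 2.* Take $\zeta\in C_c(G,A)$ from the definition of amenability. Define contractions
$$M_\zeta:F'\to L^2(G)\otimes F',\qquad(M_\zeta\xi)(h)=\zeta(h)\xi,$$
$$\tilde R_n:L^2(G)\otimes F'\to\mathcal H\otimes F,\qquad(\tilde R_n\xi)(h)=h(R_n)\xi(h),$$
where $(R_n)$ will come from Step 1. The operator $\tilde R_n$ is exactly $G$-equivariant.

Put $Z_n=\tilde R_nM_\zeta$. It is compact, since $h\mapsto h(R_n)\zeta(h)$ is a compactly supported continuous family of compact operators. The sequence is tight, since $\{h(k):h\in\operatorname{supp}\zeta\}$ is norm-compact for each $k\in\mathcal K(F)$. With suprema over $h\in\operatorname{supp}\zeta$,
$$\begin{aligned}
\|(g(Z_n)-Z_n)a\|&\le\|(g\zeta-\zeta)a\|,\\
\|[Z_n,a]\|&\le\|\zeta a-a\zeta\|+\sup_h\|[R_n,\alpha_h^{-1}(a)]\|,\\
\|(\langle\zeta,\zeta\rangle-Z_n^*Z_n)ay\|&\le|\operatorname{supp}\zeta|^{1/2}\sup_h\|(1-R_n^*R_n)\,\alpha_h^{-1}(\zeta(h)a)\,h^{-1}(y)\|.
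\end{aligned}$$
Also $\|[Z_n,ag]\|\le\|(g(Z_n)-Z_n)a\|+\|[Z_n,\alpha_g^{-1}(a)]\|$.

First choose $\zeta$ far out in its net. Then apply Step 1, with small enough tolerance, to the compact set of elements of $A$ appearing on the right. The estimate in Step 1 is uniform for $y$ in compact sets, by boundedness. This gives the lemma. ∎

**Lemma 4.2.** *For $Z\in\mathcal K(F',\mathcal H\otimes F)$ there is a bounded sequence $V_n\in\mathcal K(F',F)$ with*
$$V_n^*V_n\to Z^*Z,\qquad\limsup_n\|TV_n\|\le\|TZ\|,\qquad\limsup_n\|[V_n,z]\|\le\|[Z,z]\|.$$
*The inequalities are uniform for $T\in\mathcal L(F)$ and $z\in A\times G$ in compact sets.*

*Proof.* Using shift-absorption, put
$$\Theta(v\otimes\theta_{\xi,\eta})=(\theta_{\xi s_n(v),\eta})_n\in\ell^\infty(\mathcal K(F',F))/c_0.$$
Since $F=FB$, the relations for $s_n$ give $\Theta(Z)^*\Theta(Z')=Z^*Z'$ on elementary tensors. So $\Theta$ extends to a linear isometry on $\mathcal K(F',\mathcal H\otimes F)$.

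One checks on elementary tensors that $\Theta$ is an equivariant $\mathcal L(F)$–$\mathcal L(F')$-bimodule map, and that its values are represented by $G$-equicontinuous sequences. Let $(V_n)$ represent $\Theta(Z)$. Equicontinuity gives the uniformity. ∎

**Proposition 4.3.** *Let $e$ be a localizer on a full correspondence $F$. For every admissible $F'$ and every $y\in\mathcal C(F')$ there is $V\in\mathcal C(F',F\oplus F)$ with*
$$V^*Vy=y,\qquad(e\oplus e)V=V.$$

*Proof.* We may assume that $y$ is a path of compact contractions. Choose increasing finite sets $S_m\subseteq A$ with dense union, and an exhaustion $(K_m)$ of $G$ by compact sets.

Let $(Z_n^m)_n$ be given by Lemma 4.1 for $(S_m,K_m,1/m)$. By tightness there is a strictly increasing sequence $t_m\to\infty$ with
$$\|(1-e_t)Z_n^m\|\le1/m\qquad\text{for all }t\ge t_m\text{ and all }n.$$
Having fixed the $t_m$, we choose $n$ large for each $m$ and apply Lemma 4.2. This gives contractions $V^m\in\mathcal K(F',F)$ such that
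$$\|[V^m,z]\|,\qquad\|(1-V^{m*}V^m)ay_t\|,\qquad\|(1-e_t)V^m\|$$
are at most $3/m$ for $z\in S_m\times K_m$, $a\in S_m$ and $t\in[t_m,t_{m+2}]$.

Take continuous $f_m\ge0$ vanishing outside $(t_m,t_{m+2})$, with $\sum f_m^2\le1$ and equality for large $t$. Put
$$V_t=\Big(\sum_{m\text{ odd}}f_m(t)V^m,\ \sum_{m\text{ even}}f_m(t)V^m\Big).$$
Each sum has at most one nonzero term, so $V_t^*V_t=\sum f_m(t)^2V^{m*}V^m$. The three estimates give the result. ∎

## 5. Large projections

Call a projection $p\in\mathcal C(F)$ *large* if it is properly infinite and is full in $\mathcal C(F\oplus F')$ for every admissible $F'$.

**Proposition 5.1.** *Every element of $K_0(\mathcal C)$ is the class of a large projection. Two large projections with the same class are equivalent.*

*Proof.* By (Q4), it suffices to find one large projection. Take a full $F$, using (Q2), and a localizer $e$ on it. Let
$$e_1=\min(2e,1),\qquad e_2=(2e-1)_+$$
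act diagonally on $F_0=F\oplus F$. Both come from localizers on $F$, and $e_1e_2=e_2$.

Apply Proposition 4.3 to the localizer $(2e-1)_+$ and to $y=e_1\oplus e_1$. We obtain $V_1,V_2\in\mathcal C(F_0)$ with $e_2V_i=V_i$ and $V_i^*V_je_1=\delta_{ij}e_1$. Then $x_i=V_ie_1^{1/2}$ satisfies
$$x_i^*x_j=\delta_{ij}e_1,\qquad e_1x_i=x_i.$$
Hence $v=x_1+(1-e_1)^{1/2}$ is an isometry, equal to $1$ modulo $\mathcal C$, with $v^*x_2=0$. So $q=1-vv^*$ is a projection in $\mathcal C(F_0)$ and $qx_2=x_2$.

Given any $y\in\mathcal C(F')$, choose $V$ with $V^*Vy=y$ and $e_2V=V$. Then $W=x_2V$ satisfies $qW=W$ and $W^*Wy=y$. Thus $q$ is full. For $y=q\oplus q$, the partial isometry $Wy$ shows that $q\oplus q\precsim q$. ∎

**Lemma 5.2.** *A proper admissible correspondence $E$ is full if and only if $1_E$ is large.*

*Proof.* Suppose $E$ is full. Then $(c_t)$ is a localizer representing $1_E$, so $1_E$ is a full projection by Proposition 4.3.

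Replacing $\beta$ by a cocycle conjugate action does not change $\mathcal C(E)$. By (Q3), we may therefore assume that $B=B_0\otimes\mathcal O_\infty$, with trivial action on $\mathcal O_\infty$.

There are asymptotically central continuous paths $s_1(t),s_2(t)$ of isometries in $\mathcal O_\infty$ with orthogonal ranges. To see this, write $\mathcal O_\infty\cong\mathcal O_\infty^{\otimes\infty}$ and let $r_i$ be the generators. In successive pairs of tensor factors, rotate $r_i\otimes1$ to $r_3\otimes r_{i+2}$ and then to $1\otimes r_i$, for $i=1,2$.

Since $B$ is stable, there is an adjointable isometry $j:E\to B$, not necessarily equivariant. The elements $jzj^*\in B\times G$ depend continuously on $z$, so they asymptotically commute with the $s_i(t)$. It follows that $\sigma_i=j^*s_i(t)j$ defines an element of $\mathcal A(E)=\mathcal C(E)$, with $\sigma_i^*\sigma_k=\delta_{ik}1_E$. Hence $1_E$ is properly infinite.

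Conversely, suppose $1_E$ is large, and let $e$ be a localizer on a full $F$. Then $e$ is a limit of finite sums of elements $V^*W$ with $V,W\in\mathcal C(F,E)$. For $a$ in an ideal $I$ and $\xi,\eta\in F$,
$$\langle\xi,V_t^*W_ta\eta\rangle-\langle V_t\xi,aW_t\eta\rangle\to0.$$
So $\langle\xi,a\eta\rangle=\lim_t\langle\xi,e_ta\eta\rangle$ lies in $\overline{\operatorname{span}}\langle E,IE\rangle$. Thus $E$ is full. ∎

## 6. Proof of Theorem A

A *morphism* $\Phi:A\times G\to B\times G$ is a continuous map over $G$ that is linear on fibres and preserves products and adjoints. It is contractive on each fibre. Write $\varphi:A\to B$ for its restriction to the unit fibre.

A morphism defines a proper correspondence
$$E_\Phi=\overline{\varphi(A)B},\qquad g(\varphi(a)b)=\Phi(\alpha_g(a)g)\,b,$$
on which $z$ acts as $\Phi(z)$. Here $b'g$ acts on $B$ by $b\mapsto b'\beta_g(b)$. Composition of morphisms corresponds to the interior tensor product.

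If $\varphi$ is an isomorphism, then $E_\Phi=B$. Its $G$-action then has the form $b\mapsto u_g\beta_g(b)$, and $(\varphi,u)$ is a cocycle conjugacy.

A *model* of a projection $p\in\mathcal C(F)$ is a bounded continuous path $x_t\in\mathcal K(F,B)$ such that $x_t^*x_t$ is an asymptotic intertwiner representing $p$. Every $p$ has a model $x_t=jp_t$, where $j:F\to B$ is an adjointable isometry and the $p_t$ are compact. If $E_\Phi$ is admissible, then $1_{E_\Phi}$ has the *canonical model* $x_t=\varphi(c_t):E_\Phi\to B$, for which $x_tzx_t^*\to\Phi(z)$.

Any model satisfies $x_t(1-x_t^*x_t)a\to0$. So the maps $z\mapsto x_tzx_t^*\in B\times G$ are asymptotically multiplicative.

In the next two proofs we omit $t$, and $\approx$ means that the difference tends to zero.

**Lemma 6.1.** *If $x$ and $x'$ are models of equivalent projections, there is a continuous path of unitaries $u_t\in1+B$ with $u_tx_tzx_t^*u_t^*-x'_tzx_t'^*\to0$.*

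*Proof.* Let $v$ implement the equivalence, and put $w=x'vx^*\in B$. For $d=xa$ with $a\in A$, we have $w^*wd\approx d$ and $wd\approx x'va$.

By stability there is a norm-continuous path of isometries $r_t\in M(B)$ with $br_t\to0$ for all $b\in B$. Speeding it up, we arrange that $wr\approx0$ and $w^*r\approx0$. Put
$$Y=r|w|-|w|r^*,\qquad Y'=wr^*-rw^*.$$
These are skew-adjoint elements of $B$, and
$$Yd\approx rd,\qquad Yrd\approx-d,\qquad Y'rd\approx wd,\qquad Y'wd\approx-rd.$$
So $u=e^{\pi Y'/2}e^{\pi Y/2}$ satisfies $uxa\approx x'va$ for every $a$. Therefore $uxzx^*u^*\approx x'vzv^*x'^*\approx x'zx'^*$. ∎

**Lemma 6.2.** *Suppose $x$ is a model of $p$ and $x_tzx_t^*\to\Psi(z)$. Then $\Psi$ is a morphism, $E_\Psi$ is admissible, and $p\sim1_{E_\Psi}$.*

*Proof.* The limit is a morphism by asymptotic multiplicativity. For $a\in I$ we have $x_tax_t^*\in\Lambda(I)$, so $E_\Psi$ is admissible.

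We have $\Psi(z)x\approx xzx^*x\approx xz$. Hence $v_t=\psi(c_t)x_t:F\to E_\Psi$ is an asymptotic intertwiner. It satisfies $v^*va\approx x^*xa$ and $vv^*\psi(a)\approx\psi(a)$. ∎

**Theorem 6.3.** *Every $\kappa\in KK^G_\Lambda(A,B)$ equals $[E_\Psi]$ for a morphism $\Psi$ with $E_\Psi$ full. Two full proper correspondences $E,E'$ have the same class if and only if $1_E\sim1_{E'}$.*

*Proof.* The second statement follows from Propositions 3.1 and 5.1 and Lemma 5.2.

For the first, choose a large projection $p$ with $[p]=L(\kappa)$. A continuous map $r:[0,\infty)\to[0,\infty)$ with $r(t)\to\infty$ acts on $\mathcal A$ and $\mathcal C$ by reparametrization. It carries localizers to localizers, so $r^*L(\kappa)=L(\kappa)$.

The projection $r^*p$ is properly infinite. The ideal it generates contains $r^*e$, for $e$ a localizer on a full correspondence. So $r^*p$ is large by Proposition 4.3, and hence $r^*p\sim p$.

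Take a model $x$ of $p$, and put $\Phi^t(z)=x_tzx_t^*$. We claim that for every compact $S\subseteq A\times G$ and $\varepsilon>0$ there is $s_0$ with the following property. Whenever $s_0\le s\le s'$, there is a continuous path of unitaries $(u_t)_{t\in[s,s']}$ in $1+B$ such that
$$u_s=1,\qquad\|u_t\Phi^t(z)u_t^*-\Phi^s(z)\|\le\varepsilon\quad(z\in S).$$
Otherwise the property fails on disjoint intervals $[s_k,s_k']$ tending to infinity. Choose $r$ equal to $s_k$ on the $k$th interval. Lemma 6.1 gives a path $u_t$ with $u_t\Phi^t(z)u_t^*-\Phi^{r(t)}(z)\to0$. For large $k$, the path $u_{s_k}^*u_t$ then works on the $k$th interval, a contradiction.

Apply the claim to the sets $S_m\times K_m$ from Section 4, with $\varepsilon=2^{-m}$. We get times $s_m\uparrow\infty$ and paths $u^m$ on $[s_m,s_{m+1}]$. On that interval put
$$U_t=u^1_{s_2}\cdots u^{m-1}_{s_m}u^m_t,$$
and put $U_t=1$ for $t\le s_1$. The errors are summable, so $U_t\Phi^t(z)U_t^*$ converges to some $\Psi(z)$.

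Since $Ux$ is a model of $p$, Lemma 6.2 gives $p\sim1_{E_\Psi}$. Thus $E_\Psi$ is full by Lemma 5.2, and $[E_\Psi]=\kappa$ because $L$ is injective. ∎

*Proof of Theorem A.* Suppose first that $A$ and $B$ are stable. By Theorem 6.3, choose morphisms $\Phi$ and $\Psi$ whose correspondences are full and represent $\kappa$ and $\kappa^{-1}$. Both compositions give full correspondences of class $1$. Theorem 6.3 and Lemma 6.1, applied to canonical models, give unitary paths $u_t\in1+A$ and $v_s\in1+B$ with
$$\operatorname{Ad}u_t\circ\Psi\Phi\to\mathrm{id},\qquad\operatorname{Ad}v_s\circ\Phi\Psi\to\mathrm{id}.$$
In particular, $\varphi$ is isometric.

*Claim.* Let $S\subseteq A\times G$ be compact, $S'\subseteq B$ finite, and $\varepsilon>0$. There is a unitary path in $1+B$ from $1$ to some $W$ that commutes with $\Phi(S)$ to within $8\varepsilon$ throughout, with $\operatorname{dist}(W^*bW,\varphi(A))<\varepsilon$ for $b\in S'$.

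Fix $t$ such that $\rho=\operatorname{Ad}u_t\circ\Psi$ satisfies $\|\rho\Phi(z)-z\|<\varepsilon$ on $S$. Put $d_s=v_s\varphi(u_t)^*$, extending homomorphisms to unitizations. Then
$$d_s^*z'd_s\to\Phi\rho(z')\qquad(z'\in B\times G).$$
Choose $s_1$ so large that $\|[d_s,\Phi(z)]\|\le2\varepsilon$ for $s\ge s_1$ and $z\in S$, and that $w=d_{s_1}$ satisfies $\operatorname{dist}(w^*bw,\varphi(A))<\varepsilon$ on $S'$. The path
$$W_s=w\,d_s^*w^*d_s\qquad(s\ge s_1)$$
starts at $1$ and satisfies the commutator estimate. It converges to $w\,\varphi(\rho(w^*))$, and the second factor normalizes $\varphi(A)$. Stopping at a large $s$ proves the claim.

Let $(b_i)$ be dense in $B$. Using the claim, inductively choose paths ending at unitaries $W_n$, and elements $a_{n,i}\in A$ for $i\le n$, such that with $U_n=W_1\cdots W_n$:

* $\|U_n^*b_iU_n-\varphi(a_{n,i})\|<2^{-n}$ for $i\le n$;
* the $n$th path commutes to within $2^{-n}$ with $\Phi(S_n\times K_n)$ and with every $\varphi(a_{k,i})$, $k<n$.

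Concatenation gives a continuous path $U_t$ such that $\operatorname{Ad}U_t\circ\Phi$ converges to a morphism $\Omega$. Its restriction $\omega:A\to B$ is isometric, and $\|\omega(a_{n,i})-b_i\|\le2^{1-n}$. So $\omega$ is an isomorphism.

Lemma 6.2 gives $1_{E_\Omega}\sim1_{E_\Phi}$. Hence $E_\Omega$ is full and has class $\kappa$. This is the required cocycle conjugacy over $X$.

In general, stabilization gives an equivariant Morita equivalence $E$ over $X$ of class $\kappa$. In the unital case, $E\cong pB^n$ as a Hilbert module, for a full projection $p$ with $[p]=\kappa_*[1_A]=[1_B]$. Nonzero projections in $\mathcal O_\infty$-stable algebras are properly infinite, so $p\sim1_B$ by (Q4). Thus $E\cong B$ as a Hilbert module, which gives a cocycle conjugacy. ∎

## 7. Proof of Theorem B

Let $A_\infty=\ell^\infty(A)/c_0(A)$, and let $\mathcal F=(A_\infty\cap A')/\operatorname{Ann}(A)$ be the central sequence algebra. Multiplication defines a homomorphism $A\otimes\mathcal F\to A_\infty$.

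Assume that $A$ is $\mathcal O_\infty$-stable and $\alpha$ is residually outer. By reindexing, every separable subalgebra of $\mathcal F$ commutes with a unital copy of $\mathcal O_\infty$. Fix $g\ne1$ and put $\gamma=\alpha_g$.

**Step 1.** *For each $N$ there are isometries $t_1,\dots,t_N\in\mathcal F$ with $t_i^*t_j=t_i^*\gamma(t_j)=0$ for $i\ne j$.*

Start with isometries with orthogonal ranges. For an ordered pair $i\ne j$, take isometries $r_1,r_2$ with orthogonal ranges in the commutant of $C^*(t_i^*\gamma(t_j))$. Replace $t_i$ by $t_ir_1$ and $t_j$ by $t_j\gamma^{-1}(r_2)$. This makes $t_i^*\gamma(t_j)$ zero and preserves the relations already obtained. Repeat for every pair.

**Step 2.** *Let $a\ge0$ and $\delta,\varepsilon>0$, and let $S\subseteq A$ be finite. Let $J$ be the ideal generated by the elements $(hah-\delta)_+$, where $h$ runs over positive contractions with $\|hb\gamma(h)\|<\varepsilon$ for all $b\in S$. Then $(a-\delta)_+\in J$.*

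Otherwise the locally closed set $\{\pi\in\hat A:\pi(J)=0,\ \|\pi(a)\|>\delta\}$ is nonempty. It then contains some $\pi$ not fixed by $\gamma$. Take a vector state $\omega$ of $\pi$ with $\omega(a)>\delta$, and let $p\in A^{**}$ be its support. Then $pA^{**}\gamma(p)=0$.

As $A$ is separable, there is a positive contraction $h\in A$ with $h^m\downarrow p$ [AAP, §2]. Dini's argument on the quasi-state space gives
$$\lim_m\|h^mb\gamma(h)^l\|^2=\|pb\gamma(h)^l\|^2=\omega(b\gamma(h)^{2l}b^*).$$
The right side tends to zero as $l\to\infty$. So a high power $h^m$ is among the contractions defining $J$. But $\omega(h^mah^m)=\omega(a)>\delta$, which contradicts $\pi(J)=0$.

**Step 3.** *There is an isometry $s\in\mathcal F$ with $s^*\gamma(s)=0$.*

Call a bounded sequence of finite columns $x_n=(x_{n,i})_i$ over $A$ *free* if, for every $b\in A$,
$$\sup\Big\|\sum_ix_{n,i}^*b\gamma(x_{n,i})\otimes u_i\Big\|\to0,$$
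where the supremum is over all contractions $u_i\in\mathcal F$. The maps $a\mapsto(\sum_ix_{n,i}^*ax_{n,i})_n$ given by free sequences form an operator convex cone of maps $A\to\ell^\infty(A)$.

Fix $a\ge0$ and $\delta>0$. Apply Step 2 with $\varepsilon=1/n$ and with increasing finite sets $S_n$ of dense union. It approximates $(a-\delta)_+$ to within $\delta$ by a finite sum $\sum_id_i^*(h_iah_i-\delta)_+d_i$, where $d_i$ and $h_i$ depend on $n$. Put
$$f(t)=((t-\delta)_+/t)^{1/2},\qquad d_i'=f(h_iah_i)d_i,\qquad x_{n,i}=h_id_i'.$$
Then $\|\sum_id_i'^*d_i'\|\le(\|a\|+\delta)/\delta$, independently of $n$. Hence $(x_n)$ is bounded and free, and $\|\sum_ix_{n,i}^*ax_{n,i}-a\|\le2\delta$. By (Q1), the diagonal inclusion $A\to\ell^\infty(A)$ lies in the closure of the cone.

Given a finite subset of $A$, take a late term $(x_i)$ of a free sequence that approximates the inclusion on it. With $t_i$ from Step 1, put $Y=\sum_it_ix_i\in A_\infty$. For $b$ in the finite set,
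$$Y^*bY=\sum_ix_i^*bx_i\qquad\text{and}\qquad Y^*b\gamma(Y)=\sum_ix_i^*b\gamma(x_i)\,t_i^*\gamma(t_i)$$
are as close as we like to $b$ and to $0$, respectively.

Fix a member $c$ of an approximate unit. By (1), a suitable $cY$ has $(cY)^*(cY)$ close to $c^2$ and $(cY)^*\gamma(cY)$ close to $0$, while $\|[cY,a]\|$ is close to $\|[c,a]\|$ for finitely many given $a$. A diagonal sequence argument gives $s$.

**Step 4.** Reindex the isometries from Step 3, for finitely many $g$, so that the $G$-invariant subalgebras they generate commute. Their product works for all these $g$ at once. Another diagonal argument gives an isometry $s\in\mathcal F$ with $s^*\alpha_g(s)=0$ for every $g\ne1$.

Let $r_k$ be the generators of a unital copy of $\mathcal O_\infty$ in $\mathcal F$. Then $\delta_g\otimes\delta_k\mapsto\alpha_g(sr_k)$ extends to an equivariant map $\mathcal H\to\mathcal F$ preserving inner products. This is shift-absorption.

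**The converse.** Shift-absorption implies $\mathcal O_\infty$-stability. Suppose that $\gamma=\alpha_g$, with $g\ne1$, fixes a nonempty locally closed set pointwise. That set is the spectrum of a $\gamma$-invariant subquotient $C$. Put $s_n=s_n(\delta_1\otimes\delta_1)$. For $h\in C_+$ of norm one and $b\in C$, the elements $k=hs_ns_n^*h$ satisfy $\|k\|\to1$ and $kb\gamma(k)\to0$ as $n\to\infty$.

We now argue as in [Ks]. Let $(b_m)$ be dense in the unit ball of $C$. Induction and functional calculus give positive $k_m\in C$ of norm one with $k_mk_{m+1}=k_{m+1}$ and $\|k_mb_m\gamma(k_m)\|<1/2$. Take a pure state $\omega$ with $\omega(k_m)=1$ for all $m$.

By assumption, $\omega$ and $\omega\circ\gamma^{-1}$ are given by unit vectors $\xi,\eta$ of a single irreducible representation $\pi$. Then $|\langle\xi,\pi(b_m)\eta\rangle|<1/2$ for all $m$. This contradicts the Kaplansky density theorem. ∎

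## 8. Proof of Theorem C

Let $M$ be the space of positive measures on $G$ of total mass in $(1/2,1]$. It is a convex, second countable, locally compact model of the universal proper $G$-space [KS]. Since $G$ has no nontrivial compact subgroup, it acts freely on $M$, and it is a Lie group by the Gleason–Yamabe theorem. By Palais's slice theorem, $M\to M/G$ is a principal bundle. We take $EG=M$.

We use three further results.

**(Q5)** ([HK]; see [Me, Theorem 3.2].) There is a nuclear $G$-$C_0(M)$-algebra $P$ that is $KK^G$-equivalent to $\mathbb C$.

**(Q6)** ([GS, Theorem D].) Every amenable action on a separable nuclear algebra is $KK^G$-equivalent to an amenable, isometrically shift-absorbing action on a stable Kirchberg algebra. The action on $P$ is proper, hence amenable. So there is such a Kirchberg $G$-algebra $Q$ that is $KK^G$-equivalent to $\mathbb C$.

**(Q7)** ([K2, Theorem 3.4], [LG].) For a free proper $G$-space $Y$, passing to the quotient identifies $\mathcal RKK^G(Y;\cdot,\cdot)$ with $\mathcal RKK(Y/G;\cdot,\cdot)$, compatibly with products.

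The section algebra of a locally trivial $D$-bundle is nuclear and $\mathcal O_\infty$-stable, by permanence under extensions and inductive limits [TW]. It is also stable, by the criterion of [HR]. Indeed, write a compactly supported $a\ge0$ as a finite sum of $a_i\ge0$ supported in trivializing sets. For isometries $r_i\in M(D)$ chosen successively far out, $x=\sum r_ia_i^{1/2}$ has $x^*x$ close to $a$ and $ax$ close to $0$.

Thus (Q7) and Theorem A for the trivial group give:

**(∗)** *Two equivariant $D$-bundles over $M\times X$ with $\mathcal RKK^G(M\times X)$-equivalent section algebras descend to isomorphic bundles over $X_G$.*

In particular, the map in Theorem C is well defined.

**Lemma 8.1.** *Let $A'$ be a nuclear $G$-$C_0(X)$-algebra that, ignoring the action, is locally trivial with nonzero fibre. Then $A'$ is $\mathcal RKK^G(X)$-equivalent to a stable nuclear algebra $A$ with $\operatorname{Prim}A=X$ and an amenable, isometrically shift-absorbing action.*

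*Proof.* A direct sum over a countable trivializing cover gives a nondegenerate $C_0(X)$-linear representation of $A'$ on a Hilbert $C_0(X)$-module $H_0$ that is faithful on every fibre. The equivariant module $H=\ell^2\otimes\operatorname{Ind}H_0$ has the same properties.

Let $\mathcal T$ be the Toeplitz–Pimsner algebra of $E=H\otimes_{C_0(X)}A'$. It is a $G$-$C_0(X)$-algebra, and it is nuclear [Ka, Theorem 7.2]. The inclusion $A'\to\mathcal T$ is a $KK$-equivalence [Pi, Theorem 4.4]. Pimsner's inverse cycle and homotopy are equivariant and $C_0(X)$-linear, so it is an $\mathcal RKK^G(X)$-equivalence.

By the universal property, the fibre $\mathcal T_x$ is the Toeplitz–Pimsner algebra of $E_x=H_x\otimes A'_x$. This module is an infinite direct sum of correspondences with faithful left actions. By [FR, Theorem 3.1], a representation of $\mathcal T_x$ that is faithful on $A'_x$ is therefore faithful.

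So a nonzero ideal of $\mathcal T_x$ meets $A'_x$ in a nonzero ideal $I$. It then contains $\overline{\operatorname{span}}\langle E_x,IE_x\rangle=A'_x$. Hence $\mathcal T_x$ is simple.

The Fock representation is faithful on each fibre, so the fibre norms of $\mathcal T$ are lower as well as upper semicontinuous. Thus $\operatorname{Prim}\mathcal T=X$. Take $A=\mathcal T\otimes Q$. ∎

**Injectivity.** Suppose two $D$-systems $A$ and $B$ give isomorphic bundles over $X_G$. Then $C_0(M)\otimes A\cong C_0(M)\otimes B$, equivariantly over $M\times X$. Tensoring with $P$ over $C_0(M)$ gives $P\otimes A\cong P\otimes B$, equivariantly over $X$. By (Q5), $A$ and $B$ are $\mathcal RKK^G(X)$-equivalent. By Theorem A, they are cocycle conjugate over $X$.

**Surjectivity.** Pull back a $D$-bundle over $X_G$ to an equivariant bundle $\mathbb B$ over $M\times X$, with section algebra $B$. Put $A'=P\otimes_{C_0(M)}B$.

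Ignore the actions for a moment. Since $M$ is contractible, $B\cong C_0(M)\otimes B_0$ for the section algebra $B_0$ of a $D$-bundle over $X$. So $A'\cong P\otimes B_0$ is locally trivial. Let $A$ be given by Lemma 8.1. Then $A$ is $\mathcal RKK(X)$-equivalent to $B_0$, and hence isomorphic to it over $X$ by Theorem A for the trivial group. Thus $A$, with its action, is a $D$-system.

The two projections $p_1,p_2:M\times M\times X\to M\times X$ are equivariantly homotopic, by convexity. Homotopy invariance of bundles over the quotient gives an equivariant isomorphism $p_2^*\mathbb B\cong p_1^*\mathbb B$. Tensoring with $P$ over the second copy of $M$ gives
$$C_0(M)\otimes A'\cong B\otimes P,$$
equivariantly over $M\times X$. In $\mathcal RKK^G(M\times X)$, the left side is equivalent to $C_0(M)\otimes A$ and the right side to $B$. By (∗), the Borel construction of $A$ is the given bundle.

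Finally, any action on a $D$-bundle gives an extension to $X_G$. Conversely, by surjectivity, the restriction to $X$ of any $D$-bundle over $X_G$ carries an action. ∎

## References

[AAP] C. Akemann, J. Anderson, G. Pedersen, *Excising states of C\*-algebras*, Canad. J. Math. 38 (1986).

[BC] B. Blackadar, J. Cuntz, *The structure of stable algebraically simple C\*-algebras*, Amer. J. Math. 104 (1982).

[Bl] B. Blackadar, *K-theory for operator algebras*, 2nd ed., Cambridge, 1998.

[CKRW] D. Crocker, A. Kumjian, I. Raeburn, D. Williams, *An equivariant Brauer group and actions of groups on C\*-algebras*, arXiv:funct-an/9412002.

[Cu] J. Cuntz, *K-theory for certain C\*-algebras*, Ann. of Math. 113 (1981).

[DP] M. Dadarlat, U. Pennig, *A Dixmier–Douady theory for strongly self-absorbing C\*-algebras*, arXiv:1302.4468.

[DWW] M. Dadarlat, R. Willett, J. Wu, *Localization C\*-algebras and K-theoretic duality*, Ann. K-Theory 3 (2018).

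[EP] D. Evans, U. Pennig, *Equivariant higher Dixmier–Douady theory for circle actions on UHF-algebras*, arXiv:2201.13364.

[FR] N. Fowler, I. Raeburn, *The Toeplitz algebra of a Hilbert bimodule*, Indiana Univ. Math. J. 48 (1999).

[G1] J. Gabe, *Lifting theorems for completely positive maps*, arXiv:1508.00389.

[G2] J. Gabe, *A new proof of Kirchberg's $\mathcal O_2$-stable classification*, arXiv:1706.03690.

[G3] J. Gabe, *Classification of $\mathcal O_\infty$-stable C\*-algebras*, arXiv:1910.06504.

[Ga] E. Gardella, *A classification theorem for amenable, strongly outer actions*, arXiv:2612.11494.

[GS] J. Gabe, G. Szabó, *The dynamical Kirchberg–Phillips theorem*, Acta Math. 232 (2024); arXiv:2205.04933.

[HK] N. Higson, G. Kasparov, *E-theory and KK-theory for groups which act properly and isometrically on Hilbert space*, Invent. Math. 144 (2001).

[HR] J. Hjelmborg, M. Rørdam, *On stability of C\*-algebras*, J. Funct. Anal. 155 (1998).

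[K1] G. Kasparov, *The operator K-functor and extensions of C\*-algebras*, Math. USSR Izv. 16 (1981).

[K2] G. Kasparov, *Equivariant KK-theory and the Novikov conjecture*, Invent. Math. 91 (1988).

[Ka] T. Katsura, *On C\*-algebras associated with C\*-correspondences*, J. Funct. Anal. 217 (2004).

[Ki] E. Kirchberg, *Das nicht-kommutative Michael-Auswahlprinzip und die Klassifikation nicht-einfacher Algebren*, in C\*-algebras (Münster, 1999), Springer, 2000.

[Km] H. Kamikawa, *The homotopy groups of the equivariant automorphism group of Kirchberg algebras with compact group actions and equivariant Dadarlat–Pennig theory*, arXiv:2606.09212.

[KR] E. Kirchberg, M. Rørdam, *Purely infinite C\*-algebras: ideal-preserving zero homotopies*, Geom. Funct. Anal. 15 (2005).

[KS] G. Kasparov, G. Skandalis, *Groups acting properly on "bolic" spaces and the Novikov conjecture*, Ann. of Math. 158 (2003).

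[Ks] A. Kishimoto, *Outer automorphisms and reduced crossed products of simple C\*-algebras*, Comm. Math. Phys. 81 (1981).

[Ku] A. Kumjian, *On certain Cuntz–Pimsner algebras*, Pacific J. Math. 217 (2004).

[LG] P.-Y. Le Gall, *Théorie de Kasparov équivariante et groupoïdes I*, K-Theory 16 (1999).

[Me] R. Meyer, *On the classification of group actions on C\*-algebras up to equivariant KK-equivalence*, arXiv:1906.11163.

[OS] N. Ozawa, Y. Suzuki, *On characterizations of amenable C\*-dynamical systems and new examples*, arXiv:2011.03420.

[Pa] M. Pagliero, *Continuous actions on primitive ideal spaces lift to C\*-actions*, arXiv:2406.04297.

[Ph] N. C. Phillips, *A classification theorem for nuclear purely infinite simple C\*-algebras*, Doc. Math. 5 (2000).

[Pi] M. Pimsner, *A class of C\*-algebras generalizing both Cuntz–Krieger algebras and crossed products by $\mathbb Z$*, Fields Inst. Commun. 12 (1997).

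[PS] M. Pagliero, G. Szabó, *Classification of equivariantly $\mathcal O_2$-stable amenable actions on nuclear C\*-algebras*, arXiv:2309.12472.

[S1] G. Szabó, *The classification of Rokhlin flows on C\*-algebras*, Comm. Math. Phys. 382 (2021).

[S2] G. Szabó, *On a categorical framework for classifying C\*-dynamics up to cocycle conjugacy*, J. Funct. Anal. 280 (2021).

[S3] G. Szabó, *The uniqueness theorem for Kasparov theory*, arXiv:2601.23029.

[Tu] J.-L. Tu, *Groupoid cohomology and extensions*, Trans. Amer. Math. Soc. 358 (2006).

[TW] A. Toms, W. Winter, *Strongly self-absorbing C\*-algebras*, Trans. Amer. Math. Soc. 359 (2007).
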